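\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dfirst}{\operatorname{first}}
\newcommand{\dprev}{\operatorname{prev}}
\newcommand{\dnext}{\operatorname{next}}
\newcommand{\dlast}{\operatorname{last}}

\title{Asymptotic formulas for the length of\\ Davenport--Schinzel sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda_s(n)$ be the length of the longest Davenport--Schinzel sequence of order $s$ on $n$ symbols, and let $\alpha(n)$ be the inverse Ackermann function. The bounds of Nivasch (2010) and Pettie (2015) determine $\lambda_4(n)$ and $\lambda_5(n)$ up to a constant factor, and $\lambda_s(n)$ for $s\ge6$ up to a factor $2^{O(\alpha(n)^{t-1})}$, where $t=\lfloor(s-2)/2\rfloor$. We give estimates that are accurate to a factor $1+o(1)$.

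First, we prove asymptotic formulas for $\lambda_4(n)$ and $\lambda_5(n)$ that hold for all $n$. With Nivasch's definition of $\alpha$, the ratio $\lambda_4(n)/(n2^{\alpha(n)})$ oscillates between $5/2$ and $5$ along an explicit curve, and $\lambda_5(n)/(n\alpha(n)2^{\alpha(n)})$ oscillates between $5$ and $10$.

Second, for every $s\ge6$ we find the best possible upper and lower bounds on $\lambda_s(n)/n$ in terms of $\alpha(n)$, including the leading constants. They follow from an asymptotic formula for $\lambda_s(n)$ that holds outside certain transition ranges of $n$.
\end{abstract}

\section{Introduction}

We call an occurrence of a symbol in a sequence a \emph{letter}, and a maximal segment of equal letters a \emph{run}. A sequence has \emph{order $s$} if its restriction to any two symbols has at most $s+1$ runs, that is, if it has no alternation $abab\ldots$ of length $s+2$. If, moreover, adjacent letters are always different, it is a \emph{Davenport--Schinzel sequence}. The greatest length of such a sequence on $n$ symbols is denoted by $\lambda_s(n)$. Throughout, $s$ is fixed, implied constants may depend on $s$, and $t=\lfloor(s-2)/2\rfloor$.

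These sequences were introduced in \cite{DS}, and they control the complexity of lower envelopes and of many other geometric structures \cite{SA}. We have $\lambda_1(n)=n$ and $\lambda_2(n)=2n-1$. Hart and Sharir \cite{HS} discovered that $\lambda_3(n)=\Theta(n\alpha(n))$, and the formula $\lambda_3(n)\sim2n\alpha(n)$ is due to Klazar \cite{Kl} (upper bound) and Nivasch \cite{Niv} (lower bound).

Agarwal, Sharir, and Shor \cite{ASS} proved that $\lambda_4(n)=\Theta(n2^{\alpha(n)})$, and gave upper and lower bounds for all higher orders. For even $s$, Nivasch \cite{Niv} brought the upper bound down to their lower bound, obtaining
\begin{equation}\label{eq:old}
\lambda_s(n)=n\cdot2^{\alpha(n)^t/t!\,\pm\,O(\alpha(n)^{t-1})}.
\end{equation}
His upper bound for odd $s$ has an extra factor $\log_2\alpha(n)$ in the exponent. Pettie \cite{Pet} then showed that \eqref{eq:old} also holds for odd $s\ge7$, that $\lambda_5(n)=\Theta(n\alpha(n)2^{\alpha(n)})$, and that $\lambda_3(n)=2n\alpha(n)+O(n)$. For related problems see \cite{Pet3}, and for orders growing with $n$ see \cite{WP,Gen26}.

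As both Nivasch and Pettie point out, these bounds cannot be sharpened as long as $\alpha(n)$ is specified only up to an additive constant. Pettie also notes that no function of an integer-valued $\alpha(n)$ can follow the gradual growth of $\lambda_s(n)/n$. So an asymptotic formula for $s\ge4$ needs a definite version of $\alpha$, together with finer information about $n$.

\subsection{Our results}

We use Nivasch's versions of the Ackermann function $A$, its inverse $\alpha$, and the inverse hierarchy $\alpha_k$; they are recalled in Section~\ref{sec:ack}. For $\alpha(n)\ge4$ put
\[
\beta(n)=\alpha_{\alpha(n)-2}(n).
\]
As $n$ runs through the integers with $\alpha(n)=k$, the value $\beta(n)$ climbs from $5$ to $A(k-1)$.

\begin{theorem}\label{thm:45}
As $n\to\infty$, with $\alpha=\alpha(n)$ and $\beta=\beta(n)$,
\begin{align*}
\lambda_4(n)&\sim\frac52\,n\,2^{\alpha}\left(2-\exp\Bigl(-\frac{4\beta}{5\cdot2^{\alpha}}\Bigr)\right),\\
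\lambda_5(n)&\sim5\,n\,\alpha\,2^{\alpha}\min\left\{2,\ 3-2\exp\Bigl(-\frac{2\beta}{5\alpha2^{\alpha}}\Bigr)\right\}.
\end{align*}
\end{theorem}

In particular, $\lambda_5(n)/(\alpha(n)\lambda_4(n))$ has lower limit $1$ and upper limit $2$. This consequence does not depend on the version of $\alpha$.

To treat general $s$ we define integers $\mu_s(d)$ for $s\ge1$ and $d\ge2$. Let $\mu_1(d)=1$, $\mu_2(d)=2$, and $\mu_s(2)=2^{s-1}$. For $s,d\ge3$ let
\begin{equation}\label{eq:mu}
\mu_s(d)=2\mu_{s-1}(d)+
\begin{cases}
\bigl(\mu_s(d-1)-2\bigr)\mu_{s-2}(d),&s=3\text{ or }s\text{ even};\\
(2s-4)\mu_{s-2}(d)+\bigl(\mu_s(d-1)-2s+2\bigr)\mu_{s-3}(d),&s\ge5\text{ odd}.
\end{cases}
\end{equation}
For example,
\begin{equation}\label{eq:small}
\mu_3(d)=2d,\qquad\mu_4(d)=5\cdot2^d-4d-4,\qquad\mu_5(d)=(10d-18)2^d-4d+16.
\end{equation}
Given $s\ge4$, let $s_0=s$ and $s_j=2(t-j)+2$ for $j\ge1$. Given $n$, let $n_0=n$, $n_{j+1}=\beta(n_j)$, and $d_j=\alpha(n_j)-2$. If $n_t$ is defined, put
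\[
G_s(n)=\prod_{j=0}^{t-1}\mu_{s_j}(d_j).
\]

\begin{theorem}\label{thm:gen}
Let $s\ge4$. If $n\to\infty$ in such a way that $n_t$ is defined and $n_t/G_s(n)\to\infty$, then
\[
\lambda_s(n)\sim4t\,n\,G_s(n).
\]
For odd $s$ we then also have $\lambda_s(n)\sim2\alpha(n)\lambda_{s-1}(n)$.
\end{theorem}

The hypothesis excludes only the small values of $n_t$: we have $G_s(n)\le2^{\alpha(n)^{O(1)}}$, whereas $n_t$ ranges up to $A(\alpha(n)-t)$. For all $n$ we obtain the following optimal form of \eqref{eq:old}.

\begin{corollary}\label{cor:env}
Let $s\ge4$ and $H_s(k)=4t\prod_{j=0}^{t-1}\mu_{s_j}(k-2-j)$. As $n\to\infty$,
\[
(1-o(1))\,H_s(\alpha(n)-1)\le\frac{\lambda_s(n)}n\le(1+o(1))\,H_s(\alpha(n)).
\]
The upper bound is an asymptotic equality for $n=A(k)$, and the lower bound for $n=A(k)+1$.
\end{corollary}

For instance, $H_6(k)\sim c\,5^k2^{\binom k2}$ for a constant $c>0$, and $H_7(k)\sim2kH_6(k)$. All these results rest on an exact statement about the function $\psi_s(m,n)$, the greatest length of a sequence of order $s$ on at most $n$ symbols that is a concatenation of $m$ \emph{blocks}. A block is a possibly empty segment with no repeated symbol; equal letters may meet where two blocks do.

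\begin{theorem}\label{thm:psi}
For every $s\ge3$ there is a constant $c$ such that, for all $d\ge2$, $m$, and $n$,
\[
\psi_s(m,n)\le\mu_s(d)\,n+m\,(d+\alpha_d(m))^c.
\]
For no $s$ and $d$ can $\mu_s(d)$ be replaced by a smaller number, whatever the value of $c$.
\end{theorem}

Several ingredients come from earlier work. The first line of \eqref{eq:mu} is Nivasch's recurrence for his quantity $R_s(d)-1$, and the decomposition behind it goes back to \cite{HS,ASS}. Crossing (``interleaved'') pairs and feathers are Pettie's ideas \cite{Pet}. For $s=3$, the optimality of $2d$ is a result of Geneson \cite{Gen}. Our constructions use the substitution and shuffling operations of \cite{ASS,Niv,Pet3} and the grid of \cite{WP}. The new parts are the second line of \eqref{eq:mu}, the constructions that attain \eqref{eq:mu} exactly for $s\ge4$, and the passage from $\psi_s$ to $\lambda_s$ with no loss in the constant.

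\subsection{The Ackermann function and its inverse}\label{sec:ack}

Write $f^{(i)}$ for the $i$th iterate of $f$. Following \cite{Niv}, let $A_1(x)=2x$, $A_k(x)=A_{k-1}^{(x)}(1)$, and $A(k)=A_k(3)$. Let $\alpha_k(x)$ be the least $j$ with $A_k(j)\ge x$, and $\alpha(x)$ the least $k$ with $A(k)\ge x$. Then $\alpha_k(x)$ counts the applications of $\alpha_{k-1}$ needed to bring $x$ down to $1$. We use the following elementary facts without further mention:
\begin{gather*}
A_k(x)^p\le A_k(px)\quad(k\ge2),\qquad 2^{A_k(x)}\le A_k(x+1)\quad(k\ge3),\\
A_{k-1}^{(i)}(x)\le A_k(i+j)\quad\text{if }x\le A_k(j).
\end{gather*}
For $d=\alpha(n)-2$ we have $A_d(4)=A(d+1)<n\le A(d+2)=A_{d+1}(4)=A_d(A(d+1))$. Hence
\begin{equation}\label{eq:beta}
5\le\beta(n)\le A(d+1),\qquad\alpha_{d+1}(n)=4,
\end{equation}
and so $d_0>d_1>\cdots$.

\subsection{Organization of this paper}

The upper bounds come first: Section~\ref{sec:psi} bounds $\psi_s$, and Sections~\ref{sec:up45} and~\ref{sec:up6} bound $\lambda_s$. Section~\ref{sec:basic} gives the basic construction, from which Sections~\ref{sec:low45} and~\ref{sec:low6} derive the lower bounds. Appendix~\ref{app:mu} collects the growth estimates for $\mu_s(d)$ used throughout, and Appendix~\ref{app:depth} compares two hierarchies.

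\section{Bounding $\psi_s(m,n)$}\label{sec:psi}

Clearly $\psi_r(m,n)\le\lambda_r(n)+m$, so $\psi_r(m,n)\le rn+m$ for $r=1,2$. To \emph{contract} a segment is to keep one letter of each symbol in it, turning it into a block. The first and last letters of a symbol are \emph{terminal}, and the others are \emph{middle} letters. We write $a^+$ for a nonempty string of $a$'s. Two symbols $a,b$ \emph{cross} at a segment if, after possibly exchanging their names, the parts before and after the segment both restrict to $a^+b^+$. Two letters of a block cross if their symbols cross at that block.

\begin{lemma}\label{lem:drop}
Let $I$ be a segment of a sequence of order $r\ge3$. The symbols that also occur before $I$ form a sequence of order $r-1$ in $I$, and so do those that also occur after $I$. Those that occur on both sides form a sequence of order $r-2$. If $r$ is odd, two of the latter make at most $r-2$ runs in $I$ unless they cross at $I$.
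\end{lemma}

\begin{proof}
Each side containing both symbols extends an alternation by at least one letter. If $r$ is odd, an alternation of length $r-1$ in $I$ reads $b\ldots a$. A subsequence $ba$ on either side would extend it by two letters on that side, giving length $r+2$ in all.
\end{proof}

\subsection{Levels, visits, and feathers}

Let $S$ have $m$ blocks, and let $1=m_0<m_1<\cdots<m_\delta=m$ be powers of two. Partition $S$ into \emph{level-$u$ intervals} of $m_u$ blocks each. The \emph{distance} between two letters is the least $u$ such that one level-$u$ interval contains both. For a letter $x$, let $\dfirst(x)$, $\dprev(x)$, $\dnext(x)$, $\dlast(x)$ be its distances to the first, previous, next, and last letter of its symbol, or $\infty$ if there is no such letter.

Call $x$ a \emph{prefix end} if $\dfirst(x)<\dnext(x)$. This means that some interval contains the letters of its symbol up to $x$ and no later ones. Call $x$ a \emph{suffix start} if $\dlast(x)<\dprev(x)$. The prefix ends and suffix starts for the dyadic levels $m_u=2^u$ are called \emph{feathers}. Terminal letters are feathers.

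\begin{lemma}\label{lem:cross}
Suppose that letters $x$ of $a$ and $y$ of $b$ cross, with $a^+b^+$ on both sides, and that neither is a prefix end or a suffix start. Then $\dprev(x)=\dlast(x)=\dfirst(y)=\dnext(y)$. Consequently, of two crossing letters at least one is a feather.
\end{lemma}

\begin{proof}
We have $\dprev(x)\ge\dfirst(y)\ge\dnext(y)\ge\dlast(x)\ge\dprev(x)$. The first and third inequalities come from the crossing, and the others from the hypothesis. With dyadic levels, a letter cannot be at the same distance from an earlier and a later block.
\end{proof}

The \emph{rank} of a symbol is the distance between its first and last letters. Its \emph{home} is the interval of that level which contains it. A \emph{visit} of a symbol of rank $u\ge1$ is the nonempty set of its letters in a level-$(u-1)$ interval. For a level-$u$ interval $I$, let $\widehat S_I$ be obtained by keeping the symbols whose home is $I$ and contracting the level-$(u-1)$ intervals. The letters of $\widehat S_I$ correspond to visits, so we can speak of first, middle, and last visits.

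Now fix $s\ge3$. For $d\ge2$ and powers of two $m$, define
\[
\delta_d(1)=0,\qquad\delta_d(m)=1+\delta_d(\tau_d(m)),\qquad B_d(m)=4d(\delta_d(m)+1).
\]
Here $\tau_2(m)=m/2$. For $d\ge3$, $\tau_d(m)$ is the smaller of $m/2$ and the least power of two that is at least $\mu_s(d)B_{d-1}(m)^{s+1}$. By induction, all these functions are nondecreasing in $m$. The \emph{$d$-levels} are given by $m_{u-1}=\tau_d(m_u)$. In Appendix~\ref{app:depth} we show that
\begin{equation}\label{eq:depth}
\delta_d(m)\le\alpha_d(m)+O(\log\mu_s(d)).
\end{equation}
The definition ensures that the number $\widehat m=m_u/m_{u-1}$ of blocks of $\widehat S_I$ satisfies
\begin{equation}\label{eq:absorb}
\widehat m=2\qquad\text{or}\qquad d\ge3\ \text{ and }\ \mu_s(d)\,B_{d-1}(\widehat m)^{s+1}\,\widehat m\le m_u.
\end{equation}

\subsection{The main induction}

\begin{lemma}\label{lem:main}
Let $S$ have order $r\le s$, $n$ symbols, and $m$ blocks, where $m$ is a power of two. Let $d\ge2$ and $B=B_d(m)$.
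\begin{enumerate}
\item[(a)] $|S|\le\mu_r(d)n+B^rm$.
\item[(b)] $S$ has at most $2d^rn+2B^rm$ feathers.
\item[(c)] If $r\ge5$ is odd, there are a set $F$ of middle letters and a coloring of the other letters with $4d$ colors, such that letters of the same color do not cross and, for all $1\le w\le\mu_{r-2}(d)$,
\[
|S|+(w-1)|F|\le\bigl(\mu_r(d)+(w-1)(2r-4)\bigr)n+wB^{r+1}m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$, and then on $d$. The cases $r\le2$ are immediate, so let $r\ge3$. Take the $d$-levels and put $\delta=\delta_d(m)$. Symbols of rank $0$ have one letter each and need no further attention.

Consider a level-$u$ interval $I$ that is home to $\widehat n$ symbols. In each level-$(u-1)$ interval of $I$, their first visits and their last visits form sequences of order $r-1$, and their middle visits form a sequence of order $r-2$. We apply the induction hypothesis to these sequences with parameter $d$, and to $\widehat S_I$ with parameter $d-1$. If $\widehat m=2$ there are no middle visits, and we use $2\mu_{r-1}(d)\le\mu_r(d)$ instead.

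\emph{Part (a) for $r=3$ or $r$ even.} By \eqref{eq:absorb}, the number of letters of these symbols is at most
\[
2\mu_{r-1}(d)\widehat n+\mu_{r-2}(d)\bigl(|\widehat S_I|-2\widehat n\bigr)+3B^{r-1}m_u\le\mu_r(d)\widehat n+4B^{r-1}m_u.
\]
Sum over $I$ and over the $\delta$ levels.

\emph{Part (b).} A dyadic prefix end of a symbol is either a dyadic prefix end within its first visit, or the end of a visit that is a dyadic prefix end of $\widehat S_I$. Since $d^{r-1}+\max\{2,(d-1)^r\}\le d^r$, the same summation proves by induction that there are at most $d^rn+B^rm$ dyadic prefix ends. Suffix starts are symmetric.

\emph{Parts (a) and (c) for odd $r\ge5$.} Take the set $\widehat F$ and the coloring of $\widehat S_I$ given by (c) for $d-1$. Let $F=F_1\cup F_2$, where $F_1$ consists of the middle letters that are prefix ends or suffix starts for the $d$-levels, and $F_2$ consists of the letters that by themselves form a visit in $\widehat F$.

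Give weight $w$ to the letters of $F_2$ and weight $1$ to the rest. A one-letter visit in $\widehat F$ weighs at most $\mu_{r-2}(d)$. The other visits in $\widehat F$ form a sequence of order $r-2$ in each level-$(u-1)$ interval. By Lemma~\ref{lem:drop}, the remaining middle visits of any one color form a sequence of order $r-3$ there. So the symbols with home $I$ weigh at most
\[
2\mu_{r-1}(d)\widehat n+\mu_{r-3}(d)\bigl(|\widehat S_I|+(\widehat w-1)|\widehat F|-2\widehat n\bigr)+(4d-1)B^{r-1}m_u,
\]
where $\widehat w=\mu_{r-2}(d)/\mu_{r-3}(d)$. Since $\widehat w\le\mu_{r-2}(d-1)$, we may apply (c) to $\widehat S_I$. By \eqref{eq:mu} and \eqref{eq:absorb}, the weight is at most $\mu_r(d)\widehat n+4dB^{r-1}m_u$. Summing gives
\[
|S|+(w-1)|F_2|\le\mu_r(d)n+B^rm,
\]
which includes (a).

Next we count $F_1$. Say that a symbol \emph{grows} at level $u$ if the level-$u$ interval of its first letter contains more of its letters than the level-$(u-1)$ interval does. A symbol that grows at $k\ge1$ levels has $k-1$ prefix ends among its middle letters. Suppose that two symbols start in the same block and grow at the same $r$ levels. Then both occur in each of $r+1$ disjoint segments, which gives an alternation of length $r+2$. Hence at most $\delta^rm$ symbols have $k\ge r$. Arguing symmetrically for suffix starts, we get $|F_1|\le(2r-4)n+2\delta^{r+1}m$, and the inequality in (c) follows.

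It remains to color the letters outside $F$. We use four new colors: $1$ for first visits, $2$ for last visits, $3$ for the first letters of the visits in $\widehat F$, and $4$ for the other letters of those visits. Every other visit passes its own color to its letters.

Suppose that $x$ and $y$ cross and have the same color, so that the equalities of Lemma~\ref{lem:cross} hold. Color $1$ would give $\dprev(x)<\dlast(x)$, and color $2$ would give $\dnext(y)<\dfirst(y)$. So both visits are middle visits. The equalities then say that the two symbols have equal rank, that $x$ begins its visit, and that $y$ ends its visit. This excludes color $4$. It excludes color $3$ as well, since $y\notin F_2$. Thus the two visits have the same color in $\widehat S_I$ and cross there, a contradiction.
\end{proof}

Padding with empty blocks and using \eqref{eq:depth}, we obtain the inequality of Theorem~\ref{thm:psi} from (a). We also need a crude consequence of it.

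\begin{corollary}\label{cor:crude}
For $s\ge3$ and $d\ge2$ we have $\lambda_s(n)\le n\,\mu_s(d)\,(d+\alpha_d(n))^{O(1)}$.
\end{corollary}

\begin{proof}
An extremal sequence has length at most $sn^2$. Put $b=1+(d+\alpha_d(sn^2))^c$, with $c$ an integer as in Theorem~\ref{thm:psi}. Cut the sequence into $m$ segments with exactly $b$ symbols each, and a remainder with fewer. Contracting the segments gives $bm\le\mu_s(d)n+(b-1)m$, so $m\le\mu_s(d)n$. Each part has length at most $sb^2$.
\end{proof}

\section{The upper bounds for $s=4$ and $s=5$}\label{sec:up45}

Put $\Gamma_4(\theta)=2-e^{-\theta}$ and $\Gamma_5(\theta)=\min\{2,3-2e^{-\theta}\}$.

\begin{proposition}\label{prop:up}
Fix $s\in\{4,5\}$ and $\theta>0$. Let $d\to\infty$ and $\mu=\mu_s(d)$. If $n\ge\mu^7$ and $\alpha_d(n)\le\theta\mu$, then $\lambda_s(n)\le(2\Gamma_s(\theta)+o(1))\mu n$.
\end{proposition}

\subsection{Main and minor letters}

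Let $S$ be an extremal sequence and let $L$ be its length. Cut $S$ into \emph{windows} of length $\mu^7$, the last one possibly shorter. Add empty windows so that their number $m=O(L/\mu^7)$ is a power of two. A \emph{trace} is the nonempty set of letters of one symbol in one window. Contracting the windows gives a sequence with $m$ blocks, whose letters correspond to traces.

We take the $d$-levels of this sequence; by \eqref{eq:depth} there are $\delta\le(\theta+o(1))\mu$ of them. In this section $n_u$ denotes the number of symbols of rank $u$, and $n_{\le u}$, $n_{>u}$ are the corresponding sums.

A visit is \emph{main} if it is not a feather of its sequence $\widehat S_I$. Its traces and letters are then main too, and all others are \emph{minor}. Main visits are middle visits. By Lemma~\ref{lem:main}(a) and \eqref{eq:absorb}, the number $P_u$ of main visits of rank $u$ satisfies
\begin{equation}\label{eq:P}
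P_u\le\mu_s(d-1)n_u+m\le\mu n_u/2+m.
\end{equation}

By Lemmas~\ref{lem:drop} and~\ref{lem:cross}, the main letters of rank $u$ in a level-$(u-1)$ interval form a sequence of order $2$. All the main letters in one window also form a sequence of order $2$. Indeed, let $a,b$ be main in the window, with $a$ of higher rank. Then $a$ occurs before and after all of $b$, so the two make an odd number of runs, hence at most five. Since $b$ occurs on both sides of the window, the window sees only part of $b^+a^+b^+$.

Consider the subsequence of minor letters in a window, and one of its runs. The segment of $S$ from the first to the last letter of this run is a \emph{stretch}. It has the form $xg_1xg_2\cdots g_kx$ with $k\ge0$, where the \emph{gaps} $g_i$ are nonempty and consist of main letters. Different stretches are disjoint. Let $R$ be their total number.

\begin{lemma}\label{lem:R}
$R=o(\mu n+L)$.
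\end{lemma}

\begin{proof}
By Lemma~\ref{lem:main}(b) and \eqref{eq:absorb}, at most $2d^sn+2\delta m$ visits are feathers. Apply Lemma~\ref{lem:main}(a) to the first visits, the last visits, and the middle visits that are feathers. The number of minor traces is then at most
\[
\bigl(1+2\mu_{s-1}(d)+2d^s\mu_{s-2}(d)\bigr)n+O(\mu^6m)=O(\mu n/d+L/\mu).
\]
By Corollary~\ref{cor:crude} with parameter $3$, a window has at most $(\log^*\mu)^{O(1)}=o(d)$ stretches per minor trace.
\end{proof}

\subsection{Counting conflicts}

A \emph{link} is a pair of consecutive letters of a main visit. It is \emph{short} if both its ends are in one window, and \emph{long} otherwise. A short link has a \emph{conflict} at one of its ends if that end lies in a stretch that does not contain the other end. Let $V_u$ and $X_u$ be the numbers of main traces and of conflicts of rank $u$, and put $Z_u=2V_u+X_u$.

\begin{lemma}\label{lem:L}
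$L\le\sum_uZ_u+3R$.
\end{lemma}

\begin{proof}
No symbol $a$ lies in two gaps of a stretch of $x$. Otherwise, as $a$ occurs on both sides of the window, $S$ would contain $axaxaxa$. Call a gap \emph{closed} if its symbols occur nowhere else in the window. Every other gap contains a conflict.

A closed gap with $j$ symbols, together with the $x$ before it, has length at most $\lambda_2(j)+1=2j$. Delete all of these. At most $\sum X_u+R$ minor letters remain; delete them too. What is left of a window has order $2$, and two equal letters can be adjacent in it only across an end of a stretch. So what is left of $S$ has length at most twice its number of traces, plus $2R$.
\end{proof}

\begin{lemma}\label{lem:Z}
Let $c_u=n_{\le u}$ if $s=4$, and $c_u=n+n_{>u}$ if $s=5$. Then
\[
Z_u\le2\mu n_u+2\min\{\mu n_u,c_u\}+\varepsilon_u,\qquad\text{where }\sum_u\varepsilon_u=O(R+\delta m).
\]
\end{lemma}

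\begin{proof}
Cut the windows at both ends of every stretch, obtaining at most $m+2R$ pieces. A main trace that meets $k$ pieces has at most $2(k-1)$ conflicts. Apply the bound on $\psi_2$, window by window, to the traces with $k\ge2$. It shows that the sum of $k-2$ over these traces is at most $m+2R$. Hence $X_u\le2V_u$, up to an error of the permitted size. The bound on $\psi_2$ and \eqref{eq:P} also give $V_u\le2P_u+m\le\mu n_u+3m$. This proves the bound $4\mu n_u+\varepsilon_u$.

For the other bound, note that $V_u-P_u$ is the number of long links of rank $u$. So $Z_u-2P_u$ is a sum over these links, in which each contributes at most $2$. Call a link of rank $u$ \emph{tight} if no main letter of rank $u$ lies between its ends. The main letters of rank $u$ make at most $2P_u$ runs, so at most $P_u$ links are not tight. Tight links have disjoint interiors, so at most $m$ of them are long. Thus $Z_u$ is at most $4P_u+2m$ plus the number of conflicts of tight links. By \eqref{eq:P} and symmetry, it suffices to show that at most $c_u+\varepsilon_u$ of these conflicts occur at right ends.

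Let $a_1a_2$ be a tight link of a symbol $a$, with a conflict at $a_2$ in a stretch of $x$. The window contains $a_1xa_2x$, and $a$ occurs on both sides of it. Since $axaxaxa$ is forbidden, the trace $v$ of $x$ in this window begins between $a_1$ and $a_2$. Charge the conflict to $v$. For a given $u$, each trace is charged at most once.

If $s=4$, then $a$ and $x$ make exactly the runs $axaxa$. So $v$ is the first trace of $x$, and $x$ has rank at most $u$. This gives at most $n_{\le u}$ charges.

If $s=5$, first traces receive at most $n$ charges. If $v$ is not a first trace, the runs are exactly $xaxaxa$. The previous trace of $x$ then precedes the first $a$, and the last $x$ precedes the last $a$. As the visit of $a$ is a middle visit, this means that
\[
\dlast(v)\le u\le\dprev(v).
\]
The charges with $u=\dprev(v)$ number at most $R$ over all $u$. If $v$ precedes another trace $v'$ of $x$, then $\dprev(v')\le\dlast(v)$. So the ranges $[\dlast(v),\dprev(v))$ of the non-first traces of $x$ are disjoint, and they lie below the rank of $x$. They therefore account for at most $n_{>u}$ charges.
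\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:up}]
Put $y_u=\min\{n_u,c_u/\mu\}$ for $1\le u\le\delta$. The three lemmas give
\[
(1-o(1))L\le2\mu\Bigl(n+\sum_uy_u\Bigr)+o(\mu n).
\]
Let $\rho=(1-1/\mu)^\delta\ge e^{-\theta}-o(1)$. For $s=4$ we have $y_u\le(n-\sum_{v>u}y_v)/\mu$, and downward induction gives $\sum y_u\le(1-\rho)n$. For $s=5$ we have $y_u\le(2n-\sum_{v<u}y_v)/\mu$, and upward induction gives $\sum y_u\le2(1-\rho)n$. In both cases $\sum y_u\le n$.
\end{proof}

\section{The upper bound for $s\ge6$}\label{sec:up6}

Assume the hypothesis of Theorem~\ref{thm:gen}, with $t\ge2$. Write $G=G_s(n)$, $G_j=\prod_{i<j}\mu_{s_i}(d_i)$, and $d=d_{t-1}$. Then $d\to\infty$ by \eqref{eq:beta}. For large $n$ we have $n_j\ge G\ge2^{d_0}$ for all $j\le t$. Let $S$ be an extremal sequence, of length $L$.

Let $\ell_0$ be the least power of two that is at least $L$. For $1\le j<t$, let $\ell_j$ be the least power of two that is at least $n_j^C$, where $C$ is a large constant. Cut $S$ into \emph{$j$-windows} of length $\ell_j$, padding with empty ones as before. Each $\ell_j$ is polynomial in $n_j$, so
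\[
\alpha_{d_j}(\ell_j)\le n_{j+1}+1,\qquad\alpha_{d_j+1}(\ell_j)\le5.
\]

\subsection{Reducing to order $4$}

We define subsequences $S=S_0\supseteq S_1\supseteq\cdots\supseteq S_{t-1}$ such that $S_j$ has order $s_j$ in every $j$-window. Let $V_j$ be the number of traces of $S_j$ in $j$-windows, so $V_0\le n$.

Given $S_{j-1}$, contract its $j$-windows, and regard each $(j-1)$-window as a separate sequence. Move the traces that are terminal in these sequences to a \emph{minor class}. If $j=1$ and $s$ is odd, move the other feathers to a second minor class. The remaining traces make up $S_j$, which has the required order by Lemmas~\ref{lem:drop} and~\ref{lem:cross}.

By Theorem~\ref{thm:psi},
\[
V_j\le\mu_{s_{j-1}}(d_{j-1})V_{j-1}+n_j^{O(1)}L/\ell_j,
\]
where the exponent does not depend on $C$. So for large $C$ the last term is $O(L/G^3)$, and
\[
V_j\le G_jn+O(L/G^2).
\]

We now count the runs of each minor class, separately in each $j$-window. The terminal class has order $s_{j-1}$ there, and it has at most $2V_{j-1}$ traces. Corollary~\ref{cor:crude}, with parameter $d_j+1\le d_{j-1}$, bounds its number of runs by
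\[
d_j^{O(1)}\mu_{s_{j-1}}(d_{j-1})V_{j-1}\le d_j^{O(1)}2^{-d_j}Gn+d_0^{O(1)}L/G.
\]
Here we used $G/G_j\ge\mu_{s_j}(d_j)\ge2^{d_j}$. The feather class has order $s-2$ in each $1$-window, and by Lemma~\ref{lem:main}(b) it has at most $2d_0^sn+O(L/G^3)$ traces. Since $d_0^{O(1)}\mu_{s-2}(d_0)\le\mu_s(d_0)$ for large $d_0$, it obeys the same bound with $j=1$.

\subsection{Counting the letters}

Call the letters of $S_{t-1}$ \emph{main}. Cut $S$ in the following places:
\begin{itemize}
\item between $(t-1)$-windows;
\item at both ends of every run of every minor class;
\item on both sides of every main letter that is terminal within its $(t-1)$-window.
\end{itemize}
Each piece now has at most $t$ minor symbols, so its minor letters make $O(1)$ runs. Cut once more at both ends of each of these runs. As $d_j\ge d$ for all $j<t$, the final number of pieces is
\[
m\le d^{O(1)}2^{-d}Gn+d_0^{O(1)}L/G.
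\]

Consider a piece of length greater than $1$. Its main symbols occur on both sides of it within the same $(t-1)$-window, so they form a sequence of order $2$. The piece either has only main letters, or has the form $xg_1x\cdots g_kx$ with $x$ minor and the $g_i$ main. A symbol lying in $j$ of the gaps $g_i$ makes at least $2j+3$ runs with $x$, so $j\le t$. A gap with $b$ symbols has length at most $2b-1$. Hence a piece with $b$ main symbols has length at most $2tb+1$.

Finally, contract the pieces, and apply Theorem~\ref{thm:psi} with order $4$ and parameter $d+1$ to the main letters of each $(t-1)$-window. The sum of $b$ over all pieces is at most
\[
\mu_4(d+1)V_{t-1}+d^{O(1)}m\le(2+o(1))Gn+o(L).
\]
Therefore $L\le(4t+o(1))Gn$, the upper bound of Theorem~\ref{thm:gen}.

\section{The basic construction}\label{sec:basic}

\subsection{Frames}

A \emph{frame of order $r$} is a list of sets of symbols, called \emph{cells}. Two symbols share at most one cell, and if they share none they make at most $r+1$ runs. The \emph{size} of a frame is its number of cells plus its number of letters.

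A cell is either \emph{plain}, with at most one symbol, or of one of the four types below. The table gives the restriction of the frame to any two symbols $a,b$ of the cell, up to exchanging them; $[ab]$ marks the cell.
\begin{center}
\begin{tabular}{llll}
type&letters&restriction&capacity\\ \hline
first&first&$[ab]$, then at most $p$ runs&$r+1-p$\\
last&last&at most $q$ runs, then $[ab]$&$r+1-q$\\
nested&middle&$a^+b^+[ab]\,b^+a^+$&$2\lfloor r/2\rfloor-2$\\
crossing ($r$ odd)&middle&$a^+b^+[ab]\,a^+b^+$&$r-2$
\end{tabular}
\end{center}
We have $p=q=2$ unless stated otherwise. A frame with only plain cells is a sequence of order $r$ with some blanks.

To \emph{fill} a cell of $k\ge1$ symbols with a sequence on $N$ symbols, replace it by $\lceil k/N\rceil$ copies of the sequence on disjoint alphabets, and erase the surplus symbols. Then identify the remaining symbols with those of the cell, as follows. For a first cell, their last appearances in the filling come in the reverse order of their next appearances in the frame. For any other cell, their first appearances in the filling come in the reverse order of their previous appearances in the frame. When an empty cell is filled, it just becomes plain.

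\begin{lemma}\label{lem:fill}
Filling a cell with a sequence whose order is at most the capacity leaves a frame of order $r$.
\end{lemma}

\begin{proof}
Only the pairs within the cell are affected. For a first cell, the filling has at most $r+2-p$ runs, and the last of them merges with the run that follows. Last cells are symmetric. In the other two cases the filling starts with $b$. For a nested cell, it has at most $2\lfloor r/2\rfloor-1$ runs. This bound is odd, so it still holds after a $b$ is added at each end. For a crossing cell, the bound $r-1$ is even, so it still holds after $b$ is added in front and $a$ behind. In both cases only two more runs remain.
\end{proof}

A frame is \emph{$h$-sparse} if cells containing the same symbol are at least $h$ positions apart. Write $Y\prec Y'$ if $Y'$ is $h$-sparse for some $h$ exceeding the number of cells of $Y$.

Let $Y_1,\ldots,Y_K$ have $T_1,\ldots,T_K$ cells, and put $T=\prod T_z$. To \emph{superpose} them, form for each $z$ a row of $T/T_z$ copies of $Y_z$, all on disjoint alphabets. Then read the resulting $K\times T$ array column by column. To \emph{gather} some plain letters of a column is to move them into one cell of that column. These operations preserve sparsity and the relative order within each row.

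Suppose that $Y_1\prec\cdots\prec Y_K$. If $b$ is in a later row than $a$, then the columns spanned by $a$ contain at most one $b$. So the two symbols make at most five runs, however the columns are arranged. For $r\ge4$ we may therefore gather, in each column, the plain first letters into a first cell, the plain last letters into a last cell, and the plain middle letters into a nested cell. We call this \emph{merging} $Y_1,\ldots,Y_K$.

\subsection{Words and templates}

An \emph{$(r,d,h)$-word} is a sequence of order $r$ on some number $n$ of symbols, each occurring $\mu_r(d)$ times, that consists of at most $n/h$ blocks. For $r=1,2$ we take $1\ldots n$ and $1\ldots n\,n\ldots1$, with $n=2h$.

For $r\ge3$, an \emph{$(r,d,g)$-template} is a frame of order $r$ on $n$ symbols, each occurring $\mu_r(d)$ times, whose terminal letters lie in first and last cells. We require the following.
\begin{itemize}
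\item If $r$ is even, all middle letters lie in nested cells, and there are at most $n/g$ cells.
\item If $r\ge5$ is odd, $2r-4$ middle letters of each symbol lie in crossing cells and the others in nested cells, and there are at most $n/g$ cells.
\item If $r=3$, the middle letters are plain, and the frame consists of at most $n/g$ parts, each a first cell, a last cell, or a block of middle letters.
\end{itemize}
An $(r,1,g)$-template has no middle letters: its first cells are the rows of a $2g\times2g$ grid of symbols, and they are followed by the columns as last cells.

Let $f_2(x)=x^2$ and $f_d=A_{d-1}$ for $d\ge3$. Then $f_d^{(x)}(x)\le f_{d+1}^{(3)}(x)$ for $x\ge4$.

\begin{lemma}\label{lem:constr}
For every $r\ge3$ there are constants $C,c$ such that, for all $d\ge2$ and $g,h\ge C\mu_r(d)$, there exist
\begin{enumerate}
\item[(W)] an $(r,d,h)$-word of size at most $f_d^{(C)}(h)$;
\item[(T)] an $(r,d,g)$-template of size at most $f_d^{(g^c)}(g)$.
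\end{enumerate}
\end{lemma}

We prove this by induction on $r$, and then on $d$. The constant $c$ and the implied constants below depend on $r$ and on the constants for smaller orders, but not on $C$, which is chosen last. Write $\mu=\mu_r(d)$.

\paragraph{From templates to words.}
For each $r'<r$ take an $(r',d,h^2)$-word. Take an $(r,d-1,g)$-template, where $g=f_d^{(O(1))}(h)$ is at least $h^2$ and at least the size of each of these words. Fill each non-plain cell with the word whose order equals its capacity. By \eqref{eq:mu}, every symbol now occurs $\mu$ times. A cell of $k$ symbols yields at most $(k+g)/h^2$ blocks, so the total number of blocks is at most $(\mu+2)n/h^2\le n/h$. The size is $f_d^{(O(1))}(h)$, which proves (W). For $r=3$, each block consists only of first letters, only of last letters, or only of middle letters.

Inserting $h$ empty cells between consecutive blocks makes the word $h$-sparse, with at most $(\mu+1)n$ cells. We can also leave the first cells unfilled, or both the first and the last cells. We call the resulting $h$-sparse frames \emph{left-open} and \emph{open}; they have at most $n/h$ non-plain cells. For order $2$, the left-open frame is the first cell $\{1,\ldots,h\}$, followed by $h$ empty cells and the plain letters $h,\ldots,1$. In a left-open frame of order $r'$, each symbol occurs $\mu_{r'}(d)-\mu_{r'-1}(d)+1$ times.

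\paragraph{Templates of even order.}
Let $K=g^2$. Merge sparse $(r,d,\cdot)$-words $Y_1\prec\cdots\prec Y_K$ and discard the empty cells. There are $O(\mu n/K)$ columns, hence at most $n/g$ cells. The size is at most $f_d^{(O(CK))}(g)$, as (T) requires.

\paragraph{Templates of order $3$.}
This case follows the pattern of \cite{HS,Niv,Gen}. Start with one \emph{slot}, consisting of an empty first cell and an empty last cell. Given a frame $X$ with $k$ slots, take a $(3,d,h)$-word on $N$ symbols with $h\ge\max\{k,2g\}$. Cut its blocks of terminal letters into at most $3N/k$ chunks of length at most $k$. Replace each chunk by a fresh copy of $X$, putting the $i$th letter of the chunk into the first or last cell of the $i$th slot, according to its kind.

A copy of $X$ receives at most one letter of a new symbol $b$, and that letter is terminal. So $b$ makes at most four runs with any symbol of the copy, and the conditions on first and last cells hold. The new symbols keep their relative order. The number of symbols per slot increases by at least $1/3$. After $12g$ steps there are at most $n/(2g)$ first and last cells, and at most $n/(2g)$ middle blocks. The size is at most $f_d^{(O(Cg))}(g)$.

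\paragraph{Templates of odd order $r\ge5$.}
Let $K=g^2$. We produce the crossing letters one at a time. For $1\le k\le r-1$ and every $h\ge C\mu$, we build a \emph{stage-$k$ frame with parameter $h$}. This is an $h$-sparse frame of order $r$ with $p=k+1$ and the following properties:
\begin{itemize}
\item it has $O(\mu n)$ cells, of which at most $n/h$ are first cells, at most $n/h$ are last cells, $O(\mu n/K)$ are crossing cells, and the rest are plain;
\item all symbols have the same multiplicity, and each has one letter in a first cell, one in a last cell, and $k-1$ in crossing cells.
\end{itemize}
Stage $1$ is the open frame. To pass from stage $k\le r-2$ to stage $k+1$, choose left-open frames $D_z$ of order $r-k$ and stage-$k$ frames $X_z$, in the order
\[
D_K\prec\cdots\prec D_1\prec X_1,\qquad Y_z\prec X_{z+1}\quad(1\le z<K).
\]
Here $Y_z$ is obtained by filling the first cells of $X_z$, which have capacity $r-k$, with $D_z$. The first cells of the copies of $D_z$ are left as they are and become the first cells of $Y_z$. All parameters are at least $3h$, and the parameter of $X_z$ is at least the size of $D_z$.

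The proof of Lemma~\ref{lem:fill} shows that $Y_z$ is a frame of order $r$. Two symbols in one of its first cells make at most $2+(k+1)-1$ runs after it, so now $p=k+2$. If $X_z$ has $n$ symbols and $D_z$ has $N$, at most $2n/N$ copies of $D_z$ are used. So $Y_z$ has $O(\mu n)$ cells and at most $n/h$ first cells. The letters of a symbol in its copy of $D_z$ form its \emph{head}. \emph{Mark} the last letter of each head; it is a plain middle letter.

Superpose $Y_1,\ldots,Y_K$, and gather the marked letters of each column. To check the result, let $b$ be in a later row than $a$. The columns spanned by the head of $b$ contain at most one $a$. The columns spanned by $a$ meet $b$ either only in its head, or in a single letter. So the restriction to $a,b$ fits into $a^+b^+ab^+a^+b^+$ or $b^+a^+ba^+b^+$, and has at most $6\le r+1$ runs.

If the marked letters of $a$ and $b$ share a column, then the earlier $a$'s precede the head of $b$, and the later $b$'s follow the last $a$. The restriction is therefore $a^+b^+[ab]a^+b^+$. Thus the gathered cells are crossing cells, and there are $O(\mu n/K)$ of them. This completes stage $k+1$.

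At stage $r-1$ the first cells have capacity $1$; fill them with single letters. The multiplicity has grown by
\[
\sum_{k=1}^{r-2}\bigl(\mu_{r-k}(d)-\mu_{r-k-1}(d)\bigr)=\mu_{r-1}(d)-1.
\]
Now perform the mirror image of these $r-2$ steps on the last cells. We obtain frames, as sparse as we wish, in which each symbol has $\mu$ letters; $2r-4$ of them are in crossing cells and the rest are plain. Merge $K$ of these frames and discard the empty cells. The result has $O(\mu n/K)\le n/g$ cells, so it is a template.

Each of the $2r-3$ superpositions calls the preceding construction $K$ times, and (W) at most $K$ times, with parameters polynomial in the sizes already produced. Hence the final size is at most $f_d^{(CK^{O(1)})}(g)$. As $g\ge C$, this proves (T), and with it Lemma~\ref{lem:constr}.

\begin{proof}[End of the proof of Theorem~\ref{thm:psi}]
Fix $s$ and $d$, and let $h\to\infty$ in (W). The words have length $\mu_s(d)n$ and $m\le n/h$ blocks, and $\alpha_d(m)=O(\log h)$. So $m(d+\alpha_d(m))^c=o(n)$ for every fixed $c$.
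\end{proof}

\section{The lower-bound constructions for $s=4$ and $s=5$}\label{sec:low45}

In this section $s\in\{4,5\}$, $d\to\infty$, and $\mu=\mu_s(d)$.

\begin{proposition}\label{prop:low}
Fix $\theta\ge0$, with $\theta<\ln2$ if $s=5$, and put $U=\lfloor\theta\mu\rfloor$. There is an $N$ with $N^2\le A_d(U+4)$ and $\lambda_s(N)\ge(2\Gamma_s(\theta)-o(1))\mu N$.
\end{proposition}

A \emph{pair} consists of two adjacent letters: a last letter followed by a first letter if $s=4$, and a first letter followed by a last letter if $s=5$.

\begin{lemma}\label{lem:pairs}
For $h\ge\mu^2$ there is a sequence $W(h)$ of order $s$ and length at most $A_{d-1}(h^5)$, in which each of the $N$ symbols has $(1+o(1))\mu$ middle letters. It consists of at most $N/h$ blocks. Each block is a \emph{middle block} of middle letters, a \emph{pair block} made of pairs, or a single terminal letter.
\end{lemma}

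\begin{proof}
Merge $K=h^4$ sparse $(s,d-1,\cdot)$-words, padded so that their numbers of cells are distinct primes. Padding at most doubles these numbers, so there are $O(\mu N/K)$ columns. Fill each nested cell of $k$ symbols with $1\ldots k\,k\ldots1$. Each symbol then has $2\mu_s(d-1)-4\sim\mu$ middle letters.

The terminal letters of a column may be written after this filling in any order, so we form as many pairs as possible. By the Chinese remainder theorem, the $K$ cells of a uniformly random column are independent. Each is as likely to hold a first letter as a last letter. The expected number of unpaired terminal letters in a column is therefore at most $\sqrt K$. This gives $O(\mu N/\sqrt K)\le N/h$ blocks. The length is at most $A_{d-2}^{(O(K))}(K)\le A_{d-1}(h^5)$.
\end{proof}

We add such sequences in $U+1$ successive \emph{generations}. If the current structure $X$ has size $y\ge\mu$, counting letters and the sites defined below, the next generation uses $W=W(\mu y)$. Certain blocks of $W$ are cut into chunks of a prescribed length, at most $2y$. Each full chunk is replaced by a fresh copy of $X$, and its letters are distributed in order within that copy. Leftover letters stay where they are. There are at most $2N/\mu$ of them, where $N$ is the number of symbols of $W$.

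The new size $y'$ satisfies $y'\le A_{d-1}(y^{10})^2$, so $(y')^{10}+1\le A_{d-1}(y^{10}+1)$. Initially $y=\mu$, and $\mu^{10}+1\le A_d(3)$. Hence the final size satisfies $y^{10}\le A_d(U+4)$.

For a list $C=a_1\ldots a_k$, let $\overline C$ be its reverse and let $x*C=xa_1xa_2\cdots xa_kx$. To \emph{separate} a block $C$ is to replace it by $z*C$, with $z$ a new symbol. Then $z$ makes at most five runs with any other symbol.

\subsection{Order $4$}

\paragraph{The construction.}
Generation $0$ is $W(\mu^2)$. Each pair, in this and every later generation, is a \emph{site} and carries a list, initially empty. In generations $1,\ldots,U$, cut the middle blocks into chunks with as many letters as $X$ has sites. Append the $i$th letter of a chunk to the list of the $i$th site of its copy of $X$.

At the end, replace each site $yx$ with list $C$ by
\[
(y*C)\,(x*\overline C).
\]
Also separate all the middle blocks of generation $0$.

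\paragraph{Correctness.}
Two letters from one copy of $W$ never go to the same list, so symbols of the same generation gain no runs. Now let $a$ be of a later generation than $b$. The copy of $X$ containing $b$ receives at most one letter of $a$, and this becomes two letters. Between these two lie only letters of still later generations, and the $y$ and $x$ of the site. If $b$ is neither $y$ nor $x$, there are at most five runs. If $b=y$, then $b$ ends here, and the restriction is $a^+b^+ab^+a^+$. The case $b=x$ is symmetric. So the sequence has order $4$.

\paragraph{Analysis.}
At all times the number of sites is $(1-o(1))$ times the number of symbols. A generation with $N$ new symbols creates $(1+o(1))\mu N$ copies of old sites, so the new symbols are a fraction $(1+o(1))/\mu$ of the total. In the end, generation $0$ makes up a fraction $e^{-\theta}+o(1)$ of the symbols, and the separators a fraction $o(1)$.

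Each listed letter accounts for four adjacent pairs of unequal letters, and each letter of a separated block for two. So the number of runs per symbol is at least
\[
\mu\bigl(4(1-e^{-\theta})+2e^{-\theta}-o(1)\bigr)=(2\Gamma_4(\theta)-o(1))\mu.
\]
Keeping one letter of each run proves Proposition~\ref{prop:low} for $s=4$.

\subsection{Order $5$}

\paragraph{The construction.}
Start with a \emph{base} of $\mu$ \emph{sites}, with a \emph{post} between every two consecutive sites. Each site and each post carries a list, initially empty. All sites are initially \emph{free}. In generations $1,\ldots,U$ we do two things.
\begin{itemize}
\item Cut the middle blocks into chunks with as many letters as $X$ has posts and free sites, and append one letter to each of their lists.
\item Cut the pair blocks into chunks with as many pairs as $X$ has free sites. Each pair becomes the \emph{owner} of one such site, which is then no longer free.
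\end{itemize}
In generation $U+1$ we treat the pair blocks in the same way, but we separate the middle blocks. Every site now has an owner, of a later generation than all the letters in its list.

Consider a site with owner $xy$ and list $C$. Let $P$ and $P'$ be the lists of the posts to its left and right, taken to be empty at the ends of the base. Write the site as
\[
\bigl(x*(\overline P\,C)\bigr)\,\bigl(y*(\overline C\,P')\bigr).
\]

\paragraph{Correctness.}
A copy of the base receives at most one letter of each symbol. It never receives both an owner and a listed letter of the same generation. So symbols of the same generation gain no runs. Let $a$ be of a later generation than $b$. Again the copy of $X$ containing $b$ receives at most one letter of $a$.

Suppose that this letter is put in a list. Then $b$ can occur between its two copies only if the list belongs to a post, and $b$ is the $y$ of the site on the left or the $x$ of the site on the right. As for order $4$, there are at most five runs.

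Suppose instead that the letter is the $x$ of an owner. It is the first letter of $a$, and its expansion contains at most one $b$. So the restriction fits into $b^+a^+ba^+b^+a^+$, which has six runs. The case of $y$ is symmetric. Hence the sequence has order $5$.

\paragraph{Analysis.}
Let $\varphi$ be the fraction of sites that are free, and suppose that it is bounded away from $0$. In a generation with $N$ new symbols, the middle blocks create $(1+o(1))\mu N/(1+\varphi)$ sites. The pair blocks create only $O(N)$ sites, and $(1-o(1))N$ sites acquire an owner. So $\varphi$ decreases by $(1+o(1))(1+\varphi)/\mu$. Initially $\varphi=1$. Since $\theta<\ln2$, it stays bounded away from $0$, and after $U$ generations
\[
\varphi=2e^{-\theta}-1+o(1).
\]
In each generation, the number of symbols is asymptotic to the number of sites it owns. So the last generation makes up a fraction $\varphi+o(1)$ of the symbols. Counting as before, the number of runs per symbol is at least $\mu(4(1-\varphi)+2\varphi-o(1))=(2\Gamma_5(\theta)-o(1))\mu$. This completes the proof of Proposition~\ref{prop:low}.

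\begin{proof}[Proof of Theorem~\ref{thm:45}]
Let $d=\alpha(n)-2$ and $\mu=\mu_s(d)$. By \eqref{eq:small}, the theorem says that $\lambda_s(n)\sim2\Gamma_s(\beta(n)/\mu)\mu n$. Passing to a subsequence, we may assume that $\beta(n)/\mu\to\theta_0\in[0,\infty]$.

If $\theta_0<\infty$, the upper bound follows from Proposition~\ref{prop:up} by letting $\theta$ decrease to $\theta_0$. If $\theta_0=\infty$, apply that proposition with $d+1$ in place of $d$ and let $\theta\to0$. This is allowed because $\alpha_{d+1}(n)=4$, and it gives the bound $(2+o(1))\mu_s(d+1)n\sim4\mu n$.

For the lower bound, apply Proposition~\ref{prop:low} with $\theta=0$ or with any admissible $\theta<\theta_0$. For large $n$ we have $U+4\le\beta(n)-1$, so $N^2<n$. Concatenate $\lfloor n/N\rfloor$ copies of the sequence on disjoint alphabets, and take the supremum over $\theta$.
\end{proof}

\section{The lower-bound construction for $s\ge6$}\label{sec:low6}

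Assume the hypothesis of Theorem~\ref{thm:gen}, with $t\ge2$. For $j=t-1,\ldots,0$ we build a sequence $Q_j$ of order $s_j$ and length at most $\log_2n_j$. Each of its symbols occurs $2\prod_{i=j}^{t-1}\mu_{s_i}(d_i)$ times, and it consists of blocks of average length $\Omega(n_t)$.

Let $d=d_{t-1}$. To obtain $Q_{t-1}$, merge $K$ sparse $(4,d,\cdot)$-words, and fill every cell of $k$ symbols with $1\ldots k\,k\ldots1$. The average block length is $\Omega(K)$. The length is at most $A_{d-1}^{(O(K))}(A_d(3))$, so we can choose $K=\Theta(n_t)$ and keep it below $A_d(n_t-2)\le\log_2n_{t-1}$.

Given $Q_{j+1}$, take an $(s_j,d_j,g)$-template with $g=\lfloor\log_2n_{j+1}\rfloor$. Lemma~\ref{lem:constr} applies, since $g\ge n_t$ and $n_t/G_s(n)\to\infty$. Every capacity is at least $s_{j+1}$, so we may fill every cell with $Q_{j+1}$. The result is $Q_j$. The multiplicity is multiplied by $\mu_{s_j}(d_j)$. Rounding up at most doubles the total number of copies of $Q_{j+1}$, so the average block length is at worst halved. The length is at most
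\[
A_{d_j}(g^{O(1)})\le A_{d_j}(n_{j+1}-2)\le\log_2n_j.
\]

Let $Q_0$ have $N$ symbols. It has length $2G_s(n)N$ and $O(G_s(n)N/n_t)=o(N)$ blocks. Replace each block $a_1\ldots a_k$ by
\[
z\,(a_1z)^t\,(a_2z)^t\cdots(a_kz)^t,
\]
with a new symbol $z$ for each block. The old symbols gain no runs with each other, and $z$ makes at most $2t+3\le s+1$ runs with any symbol. We obtain a Davenport--Schinzel sequence of order $s$ on $(1+o(1))N$ symbols, of length at least $4tG_s(n)N$. Since $N\le\log_2n$, concatenating copies gives $\lambda_s(n)\ge(4t-o(1))G_s(n)n$.

Together with Section~\ref{sec:up6}, this proves the formula of Theorem~\ref{thm:gen} for $s\ge6$. For $s=4,5$ it is a special case of Theorem~\ref{thm:45}. The statement about odd $s$ follows from \eqref{eq:odd} in Appendix~\ref{app:mu}.

\begin{proof}[Proof of Corollary~\ref{cor:env}]
If $\sqrt{A(k)}\le n\le A(k)$, then $n_j=A(k-j)$ for $1\le j\le t$. So Theorem~\ref{thm:gen} gives $\lambda_s(n)\sim H_s(k)n$ in this range.

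We also have $\lambda_s(n')\ge\lfloor n'/n''\rfloor\lambda_s(n'')$ for all $n',n''$. Let $\alpha(n)=k$. Comparing $n$ with $A(k)$ gives the upper bound when $n<\sqrt{A(k)}$. Comparing $n$ with $\lceil\sqrt{A(k-1)}\rceil$ gives the lower bound. Finally, deleting the rarest symbol shows that $\lambda_s(n)\ge(1-2/(n+1))\lambda_s(n+1)$, so $\lambda_s(A(k)+1)\sim\lambda_s(A(k))$.
\end{proof}

\section{Conclusion and open problems}

An asymptotic formula for $\lambda_s(n)$, valid for all $n$, is now available for every $s\le5$. For $s\ge6$ we have not reached this goal. Corollary~\ref{cor:env} holds for all $n$ and is optimal as a bound in terms of $\alpha(n)$, but Theorem~\ref{thm:gen} says nothing when $n_t$ is undefined or is $O(G_s(n))$. What are the transition curves there? The case of bounded $\beta(n)$ looks hardest. In it, the cells of our templates have bounded size, and we expect the leading constant to depend on exact values of finite extremal problems of lower order.

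For $s=3$, the analogous question concerns the second term: is there an explicit bounded function $c(n)$ such that $\lambda_3(n)=(2\alpha(n)+c(n)+o(1))n$?

\appendix

\section{The growth of $\mu_s(d)$}\label{app:mu}

The formulas \eqref{eq:small} follow by substitution into \eqref{eq:mu}. For $s,d\ge3$, the recurrence expresses $\mu_s(d)$ as a sum of $\mu_s(d-1)$ terms. Two of them equal $\mu_{s-1}(d)$, and the others equal $\mu_{s-2}(d)$ or $\mu_{s-3}(d)$. (The coefficients are nonnegative because $2^{s-1}\ge2s-2$.) By induction, $\mu_s(d)$ is nondecreasing in $d$, and
\[
2\mu_{s-1}(d)\le\mu_s(d)\le\mu_{s-1}(d)\mu_s(d-1).
\]
For $s\ge4$ this gives $2\mu_{s-1}(d)\le\mu_{s-2}(d)\mu_s(d-1)$, and hence
\[
\mu_{2t}(d)\,\mu_s(d-1)\le\mu_s(d)\le2\mu_{s-2}(d)\,\mu_s(d-1).
\]
Therefore $\mu_s(d)\ge2\mu_s(d-1)$ and $\mu_s(d)\ge2^d$. By induction on $s$, $\log\mu_s(d)$ is $\Omega(d^t)$ and $O(d^t\log d)$.

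Let $s\ge5$ be odd. The last estimate shows that $\epsilon_d=\mu_{s-2}(d)/\mu_{s-1}(d)$ is $2^{-\Omega(d)}$. By \eqref{eq:mu},
\begin{align*}
\mu_s(d)&=2\mu_{s-1}(d)+\mu_{s-3}(d)\mu_s(d-1)+O(\mu_{s-2}(d)),\\
\mu_{s-1}(d)&=\mu_{s-3}(d)\mu_{s-1}(d-1)+O(\mu_{s-2}(d)).
\end{align*}
So the ratio $\rho_d=\mu_s(d)/\mu_{s-1}(d)$ satisfies $\rho_d=2+(1+O(\epsilon_d))\rho_{d-1}$. It follows that
\begin{equation}\label{eq:odd}
\mu_s(d)\sim2d\,\mu_{s-1}(d)\qquad(s\ge5\text{ odd}).
\end{equation}
Finally, $\mu_6(d)/\mu_6(d-1)=5\cdot2^d(1+O(d2^{-d}))$. So $\mu_6(d)$ is asymptotic to a constant times $5^d2^{\binom{d+1}2}$, which gives the form of $H_6$ stated in the Introduction.

\section{Comparing $\delta_d$ with $\alpha_d$}\label{app:depth}

Put $p=s+2$ and $M_d=2\mu_s(d)(12dp)^{s+1}$. We show by induction on $d$ that
\[
\delta_d(m)\le\alpha_d(m)+p\log_2M_d,
\]
which implies \eqref{eq:depth}. For $d=2$ we have $\delta_2(m)=\alpha_2(m)$.

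Let $d\ge3$ and $2\le m\le x^p$, and put $y=\max\{\alpha_{d-1}(x),M_d\}$. Since $\alpha_{d-1}(x^p)\le p\alpha_{d-1}(x)$, the induction hypothesis gives $\delta_{d-1}(m)+1\le3py$. Hence
\[
\tau_d(m)\le2\mu_s(d)(12dpy)^{s+1}=M_d\,y^{s+1}\le y^p.
\]
Starting from $x=m$, at most $\alpha_d(m)$ applications of $\tau_d$ therefore bring $m$ down to at most $M_d^p$. Each further application at least halves it.

\end{document}
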